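# The minimum degree and the number of edges of colour-critical graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the largest possible minimum degree of a 4-critical graph on $n$ vertices is $\Theta(n/\log n)$, and that for 5-critical graphs it is $\Theta(n)$. In particular, 4-critical graphs cannot have linear minimum degree, which answers a question of Erdős. Our examples also prove Dirac's conjecture that 4-critical graphs can have arbitrarily high connectivity. We then show that for every $k\ge 43$ the maximum number of edges of a $k$-critical graph is $\big(\frac{k-5}{2(k-4)}+o(1)\big)n^2$. This solves a 1949 problem of Erdős for all but finitely many $k$. We also improve Toft's lower bounds from 1970 for every $k\ge4$ other than 6.

## 1. Introduction

A graph is *$k$-critical* if it has chromatic number $k$ and all its proper subgraphs are $(k-1)$-colourable. Dvořák and Feghali [8] determined the asymptotic maximum density of planar 4-critical graphs. We consider the two classical questions of Erdős on the density of unrestricted critical graphs; see [4] and Problems 917 and 1032 in [3]. Throughout, $k\ge4$ is fixed and logarithms have base 2.

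### Minimum degree

Let $g_k(n)$ be the largest minimum degree of a $k$-critical graph on $n$ vertices. Erdős asked for the order of magnitude of $g_k(n)$, and specifically whether $g_4(n)\ge cn$ for some $c>0$.

Dirac's join of two odd cycles [5] gives linear minimum degree for $k\ge6$. Simonovits [13] and Toft [16] constructed 4-critical graphs of minimum degree $\Omega(n^{1/3})$ in 1972. To my knowledge this exponent had not been improved, no sublinear upper bound was known, and linearity was also open for $k=5$. A related conjecture of Dirac from 1960 asserts that $r$-connected 4-critical graphs exist for every $r$. Dobrynin, Melnikov and Pyatkin [6, 7] verified it for small $r$.

**Theorem 1.** For all sufficiently large $n$:

- (a) Every 4-critical graph on $n$ vertices has a vertex of degree at most $17n/\log n$.
- (b) Some 4-critical graph on $n$ vertices has vertex-connectivity, and hence minimum degree, at least $n/(217\log n)$.
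- (c) For $k\ge5$ we have $g_k(n)\ge n/32-O(1)$.

Thus $g_4(n)=\Theta(n/\log n)$, and $g_k(n)=\Theta(n)$ for every $k\ge5$.

### Number of edges

Let $f_k(n)$ be the maximum number of edges of a $k$-critical graph on $n$ vertices. In 1949 Erdős asked for $\lim f_k(n)/n^2$. Toft [15] constructed graphs with asymptotic densities
$$\frac1{16}\ \ (k=4),\qquad \frac4{31}\ \ (k=5),\qquad \frac12-\frac{3}{2k-\delta_k}\ \ (k\ge6),$$
where $\delta_k=0,\frac87,\frac{44}{23}$ for $k\equiv0,1,2\pmod 3$. Erdős conjectured that the value $\frac12(1-\frac3k)$ is correct when $3\mid k$.

For large $n$, Stiebitz [14] proved $f_k(n)\le\frac12(1-\frac1{k-2})n^2$. Luo, Ma and Yang [12] lowered the coefficient by $\frac1{36(k-1)^2}$ and proved $f_4(n)<0.164n^2$. They report that Toft's constants had never been improved, and that the limit was not known to exist for any $k\ge4$. I also recall an unrefereed 2026 note of Q. Gu announcing the lower bound $2/5$ for $k=12$. I have not been able to consult it and do not use it.

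**Theorem 2.**

- (a) For $k\ge6$ we have $f_k(n)\ge\frac12\big(1-\frac1{k-4}\big)n^2-O(n^{3/2})$.
- (b) For $k\ge43$ and large $n$ we have $f_k(n)\le\frac12\big(1-\frac1{k-4}\big)n^2$.
- (c) We have $f_4(n)\ge\big(\frac1{14}-o(1)\big)n^2$ and $f_5(n)\ge\frac17n^2-O(n^{3/2})$.

This determines Erdős's limit for all $k\ge43$ and refutes his conjectured value for $k=9,12,15,\dots$. The limit remains undetermined for $4\le k\le42$.

### Conventions and standard facts

Suppose $G$ is not $(k-1)$-colourable. Call an edge $e$ *essential* if $G-e$ is $(k-1)$-colourable. A minimal non-$(k-1)$-colourable subgraph of $G$ is $k$-critical and contains every essential edge. As in [8], it therefore suffices to construct graphs with many essential edges.

We use two standard facts; see [11].

- The Hajós sum of $k$-critical graphs with $n_1,n_2$ vertices and $e_1,e_2$ edges is $k$-critical. It has $n_1+n_2-1$ vertices and $e_1+e_2-1$ edges, and no vertex degree decreases.
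- There are $k$-critical graphs of every order at least $k+2$.

## 2. Proof of Theorem 1(a)

The proof combines two ideas from algorithms: reducing 3-colouring of dense graphs to 2-SAT (Edwards [9]), and conditioning a distribution before rounding it (as in [2]).

Let $G$ be 4-critical, with $n$ vertices and minimum degree $\delta\ge3$. For every edge $e$, fix a 3-colouring $\phi_e$ of $G-e$. For nonempty $F\subseteq E(G)$, put
$$p_F(v,c)=\frac{|\{e\in F:\phi_e(v)=c\}|}{|F|},\qquad L_F(v)=\{c:p_F(v,c)>0\}.$$
If $uv$ is an edge, then $\phi_{uv}$ is the only one of these colourings that can give $u$ and $v$ the same colour. Hence
$$p_F(u,c)+p_F(v,c)\le1+1/|F|.\tag{1}$$
Call $v$ *undecided* for $F$ if $|L_F(v)|=3$ and $\max_c p_F(v,c)<3/4$.

**Lemma 3.** Suppose a graph on at most $n$ vertices cannot be coloured from given lists of size two. Then the same holds for some subgraph with at most $4n$ edges.

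*Proof.* This is a 2-SAT instance with at most $2n$ literals, and every arc of its implication digraph comes from an edge of the graph. A 2-SAT instance is unsatisfiable if and only if some literal and its negation can be reached from each other [1]. Take two such directed paths, each with fewer than $2n$ arcs, and keep the corresponding edges. ∎

**Lemma 4.** If $|F|>8n$, then some vertex is undecided for $F$.

*Proof.* Suppose not, and put $\mu(v)=\max_c p_F(v,c)$. These values cut $[\frac12,\frac34]$ into at most $n+1$ intervals. So there are $\frac12\le\tau<\tau'\le\frac34$ such that no $\mu(v)$ lies in $(\tau,\tau')$ and
$$\tau'-\tau\ge\frac1{4(n+1)}>\frac1{|F|}.$$
Partition the vertices into $A=\{v:\mu(v)\ge\tau'\}$ and $B=\{v:\mu(v)\le\tau\}$.

Allow each vertex of $A$ only its most frequent colour. Allow each $v\in B$ the colours in $L_F(v)$. Such a vertex has $\mu(v)<3/4$ and is not undecided, so it has exactly two allowed colours.

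Every allowed colour has frequency at least $1-\tau$, and at vertices of $A$ it has frequency at least $\tau'$. Since $\tau'+1-\tau>1+1/|F|$, inequality (1) shows that a vertex of $A$ shares no allowed colour with any neighbour. As $G$ is not 3-colourable, $G[B]$ is not $L_F$-colourable.

By Lemma 3, some subgraph $H\subseteq G[B]$ with at most $4n$ edges is not $L_F$-colourable. But for any $e\in F\setminus E(H)$, the colouring $\phi_e$ restricts to an $L_F$-colouring of $H$. This is a contradiction. ∎

Now consider the potential $\Psi(F)=\sum_v|L_F(v)|$, which lies between $n$ and $3n$. Suppose $|F|>16n$, and let $v$ be undecided for $F$. Its two most frequent colours $a,b$ each have frequency at least $1/8$.

Some $\phi_e$ with $e\in F$ gives $v$ the third colour. In that colouring, all but at most one of the neighbours of $v$ have colour $a$ or $b$. We may therefore assume that $a\in L_F(u)$ for at least $(\delta-1)/2$ neighbours $u$ of $v$. Put
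$$F'=\{e\in F:\phi_e(v)=a\text{ and }e\text{ is not incident with }v\}.$$
Then $|F'|\ge|F|/8-n\ge|F|/16$. Lists only shrink in passing from $F$ to $F'$, and $a\notin L_{F'}(u)$ for every neighbour $u$ of $v$. Hence $\Psi(F')\le\Psi(F)-(\delta-1)/2$.

Start with $F=E(G)$ and repeat this step until $|F|\le16n$. There are at most $4n/(\delta-1)$ steps, so
$$\delta n/2\le|E(G)|\le16n\cdot16^{4n/(\delta-1)}.$$
Thus $(\delta-1)\log(\delta/32)\le16n$, which gives $\delta\le(16+o(1))n/\log n$. ∎

## 3. Proof of Theorem 1(b)

We build a graph in which a 3-colouring would have to select two root-to-leaf paths in binary trees. Each pair of paths will be obstructed by a single edge. We spread these edges evenly over the $O(\log n)$ levels of the trees.

The colours are the elements of $\mathbb Z_3$. In this section $a,b,c$ always denote the three colours in some order. Let $h$ be large, and put
$$m=2^{h-1},\qquad d=\lfloor m/(h+20)\rfloor.$$

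### 3.1 The construction

**Trees.** For each $i\in\mathbb Z_4$, take a complete binary tree with root $r_i$ and with $2m$ leaves, at depth $h$. Extend each leaf downwards to a path, called a *tail*, having between 6 and 20 vertices including the original leaf. Call the resulting tree $T_i$. Add the edges $r_0r_2$ and $r_1r_3$.

**Rest colours.** Give every tree vertex $v$ a *rest colour* $\rho(v)$. Roots have rest colour 0. The two children of a branching vertex receive the two colours different from its rest colour. On a tail beginning with rest colour $s$, follow the sequence
$$s,\ s+1,\ s+2,\ s,\ s+2,\ s+1,\ s,\dots$$
of period six.

**Routes.** A *route* is a path in some $T_i$ from the root to the end of a tail. For $v$ on a route $P$, let $\sigma_P(v)$ be the rest colour of the next vertex of $P$. For the last vertex, use the next term of the periodic sequence. The *type* of $v$ on $P$ is $(\rho(v),\sigma_P(v))$.

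A tail vertex lies on only one route, and all six types occur on every tail. Let $w(P,a,b)$ be the first vertex of type $(a,b)$ on the tail of $P$.

**Palette and guards.** Add a triangle $z_0z_1z_2$, and put $\rho(z_a)=a$. Join each tail vertex of type $(a,b)$ to $z_c$. For each route $P$ and each type $(a,c)$, add a *guard* $y(P,a,c)$ adjacent to $z_a$ and $w(P,a,b)$.

**Watching.** The *sign* of a route $P$ in $T_i$ is $\sigma_P(r_i)\in\{1,-1\}$. Let $\mathcal R(i,\varepsilon)$ be the class of the $m$ routes in $T_i$ of sign $\varepsilon$. A route in $\mathcal R(i,\varepsilon)$ *watches*

- the routes in $\mathcal R(i+1,\varepsilon)$, *forwards*;
- the routes in $\mathcal R(i-1,-\varepsilon)$, *backwards*.

Of any two routes in consecutive trees, exactly one watches the other.

Label each route $P$ with a number $\lambda(P)\in\{0,\dots,h+19\}$ and a type $\tau(P)$. Do this so that in each of the eight classes, every value of $\lambda$ and every value of $\tau$ occurs at least $d$ times.

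When $P$ watches $Q$, define a vertex $x(P,Q)$ of $Q$ as follows.

- Forwards, it is the vertex of $Q$ at depth $\lambda(P)$, or the last vertex of $Q$ if $Q$ is too short.
- Backwards, it is $w(Q,\tau(Q))$.

If $x(P,Q)$ has type $(a,c)$ on $Q$, join it to $y(P,a,c)$. Repeated edges are identified. This completes the graph $G$.

Let $X_P=\{x(P,Q):P\text{ watches }Q\}$. Two properties follow directly from the definitions.

- **(G1)** The guards are pairwise nonadjacent. The neighbours of $y(P,a,c)$ are $z_a$, $w(P,a,b)$ and some vertices of $X_P$. All of them have rest colour $a$.
- **(G2)** If $P$ is in $T_i$, then $X_P$ lies in $T_{i-1}\cup T_{i+1}$ and meets each route at most once.

The order of $G$ is $56m-1$ plus the number of vertices in its $8m$ tails. It can be any integer in $[104m-1,\,216m-1]$. These intervals cover all large integers, so we may assume $|V(G)|=n$. For large $n$ we then have $d\ge n/(217\log n)$.

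### 3.2 Colourings

In a colouring, call a non-guard vertex *moved* if its colour differs from its rest colour.

**Lemma 5.** The graph $G$ is not 3-colourable.

*Proof.* Suppose there is a 3-colouring, and name the colours so that each $z_a$ has colour $a$. A moved branching vertex has the rest colour of one of its children, so that child is moved. A moved tail vertex of type $(a,b)$ must have colour $b$, so its successor, if any, is moved. Every moved root therefore begins a route $P$ coloured by $\sigma_P$.

At least one of $r_0,r_2$ is moved, and so is at least one of $r_1,r_3$. This gives two such routes $P,Q$ in consecutive trees, where we may assume that $P$ watches $Q$. Let $(a,c)$ be the type of $x(P,Q)$ on $Q$. The neighbours $z_a$, $w(P,a,b)$ and $x(P,Q)$ of $y(P,a,c)$ have colours $a$, $b$ and $c$. This is a contradiction. ∎

**Lemma 6.** Suppose $P$ watches $Q$. Let $x=x(P,Q)$ have type $(a,c)$ on $Q$, and put $y=y(P,a,c)$.

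1. The edges from $y$ to $x$ and to $w(P,a,b)$ are essential.
2. If $P$ watches $Q$ forwards and $x$ is a tail vertex, then the edges from $x$ to $z_b$ and to its parent are essential.

*Proof.* (1) Colour $P$ by $\sigma_P$, colour $Q$ by $\sigma_Q$, and give all other non-guard vertices their rest colours. This respects the tree edges and the edges to the palette. Each of $r_0r_2$ and $r_1r_3$ has exactly one end coloured 0. So the colouring is proper on the non-guard vertices.

By (G1), a guard can be coloured unless it has two moved neighbours of different colours. By (G2), each set $X_R$ contains at most one moved vertex. For $R\notin\{P,Q\}$ the tail of $R$ is not moved, so the guards of $R$ can be coloured.

Consider the guards of $Q$, and let $\varepsilon$ be the sign of $P$. In the tree containing $P$, the routes watched by $Q$ have sign $-\varepsilon$, so they meet $P$ only at the root. This root is therefore the only possible moved vertex of $X_Q$. The only guard of $Q$ that can be adjacent to it is $y(Q,0,-\varepsilon)$. Both the root and $w(Q,0,\varepsilon)$ have colour $\varepsilon$, so all guards of $Q$ can be coloured.

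The moved vertex of $X_P$ is $x$. Apart from $y$, the only guard of $P$ that can be adjacent to it is $y(P,a,b)$. Both $x$ and $w(P,a,c)$ have colour $c$, so this guard can also be coloured.

We have now coloured $G-y$. The vertex $y$ has exactly one neighbour of colour $c$, namely $x$, and exactly one of colour $b$, namely $w(P,a,b)$. This proves (1).

(2) Start from the same colouring of the non-guard vertices. Return the vertices after $x$ on $Q$ to their rest colours, and recolour $x$ with $b$ or with $a$. The only monochromatic edge is $xz_b$ in the first case, and the edge from $x$ to its parent in the second.

It remains to colour the guards. Those of routes other than $P,Q$ can be coloured as before. In the tree containing $P$, the route $Q$ watches backwards, so there $X_Q$ lies in tails of routes other than $P$. Thus $X_Q$ has no moved vertex, and the guards of $Q$ can be coloured.

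Finally, $x$ lies on only one route, so $y$ is its only neighbour among the guards of $P$. The other guards of $P$ have just one moved neighbour, and $y$ can now receive colour $c$. ∎

### 3.3 Connectivity

Let $G^*$ be the spanning subgraph of $G$ formed by the essential edges. We show that $G^*$ is $d$-connected. Any 4-critical subgraph of $G$ then contains $G^*$, which proves Theorem 1(b).

The *cluster* of a route consists of its tail and its six guards. Clusters are pairwise disjoint. The choice of labels gives two facts.

- Each vertex of a route $Q$ equals $x(P,Q)$ for at least $d$ routes $P$ that watch $Q$ forwards.
- Each guard of a route $P$ is joined to $x(P,Q)$ for at least $d$ routes $Q$ that $P$ watches backwards.

By these facts and Lemma 6, each cluster is connected in $G^*$. Also, every tree vertex and every guard has $G^*$-neighbours in at least $d$ clusters. Each palette vertex has a $G^*$-neighbour in every cluster.

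Delete fewer than $d$ vertices from $G^*$, and call a cluster *intact* if it loses none. Every remaining vertex has a neighbour in an intact cluster. Every class contains a route with $\lambda=h$ whose cluster is intact.

Each cluster of $\mathcal R(i,\varepsilon)$ is adjacent to each cluster of $\mathcal R(i-1,-\varepsilon)$. So the intact clusters of these two classes lie in one component. Moreover, a cluster of $\mathcal R(i,\varepsilon)$ with $\lambda=h$ is adjacent to every cluster of $\mathcal R(i+1,\varepsilon)$, since tails begin at depth $h$. These adjacencies link all eight classes, so the remaining graph is connected. ∎

## 4. Proof of Theorem 1(c)

Take a clique $z_1z_2z_3z_4$ and two odd cycles $u_1\dots u_M$ and $v_1\dots v_N$. Join $z_4$ to every $u_i$, and $z_3$ to every $v_j$. For each cycle vertex $w$, add a vertex $w'$ adjacent to $w,z_1,z_2$. For every $i,j$, add the edge
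$$e_{ij}=\begin{cases}u_i'v_j&\text{if }i+j\text{ is even},\\ u_iv_j'&\text{if }i+j\text{ is odd}.\end{cases}$$
We always give $z_c$ colour $c$.

In a 4-colouring, some $u_i$ would have colour 3 and some $v_j$ would have colour 4. Then $u_i'$ has colour 4 and $v_j'$ has colour 3, so $e_{ij}$ is monochromatic. Hence the graph is not 4-colourable. We now exhibit essential edges.

- **Every $e_{ij}$.** Give $u_i,v_j'$ colour 3, and give $u_i',v_j$ colour 4. Colour the remaining paths of the two cycles with 1 and 2. Give all other $u_l'$ colour 3 and all other $v_l'$ colour 4. In this colouring $\phi_{ij}$, only $e_{ij}$ is monochromatic.
- **Every $z_4u_i$ and $z_3v_j$.** In $\phi_{ij}$, recolour $u_i$ with 4 and all primed vertices with 3. Only $z_4u_i$ is then monochromatic. The edge $z_3v_j$ is symmetric.
- **The edges $z_1u_i'$ and $z_2u_i'$ for odd $i$.** In $\phi_{i1}$, the vertices $v_3,v_5,\dots,v_N$ share one colour, which we may choose to be 1 or 2. Recolour $u_i'$ with the other colour $c\in\{1,2\}$. Only $z_cu_i'$ is then monochromatic.

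Thus there is a 5-critical graph of order $2M+2N+4$ with minimum degree at least $(\min(M,N)-1)/2$. Taking $|M-N|\le2$ gives minimum degree $n/8-O(1)$ for every large $n$ divisible by 4.

Hajós sums of at most four such graphs of nearly equal order give every large order $n$, with minimum degree at least $n/32-O(1)$. Adding $k-5$ universal vertices gives the result for every $k\ge5$. ∎

## 5. Proof of Theorem 2(a) and (c)

As in [8], we attach small gadgets to a dense core in order to make its edges essential.

Put $r=k-1\ge3$. Let $H$ be a graph whose vertex set is partitioned into *parts*, each a copy of the grid $[m]^2$. Write $X(p)$ for the vertex of part $X$ at position $p$.

A *mode* $\mu$ specifies an ordered pair $X,Y$ of distinct *pinned* parts, each with its own triple of distinct colours. It also specifies a list of one or two colours for each other part. For $p,q\in[m]^2$, define a list assignment $L_{\mu,p,q}$ as follows.

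- If $X$ has triple $(c,c',c'')$, then $X(p)$ gets $\{c\}$, the rest of its row gets $\{c'\}$, and the other rows of $X$ get $\{c''\}$.
- The part $Y$ is treated in the same way, using its own triple and the position $q$.
- Every other vertex gets the list of its part.

The mode *certifies* a pair $X',Y'$ of completely joined parts if, for all $p,q$, the graph $H$ is not $L_{\mu,p,q}$-colourable but $H-X'(p)Y'(q)$ is.

**Lemma 7.** Fix $M$ and $N$. Suppose that for every $m$ there is such a graph $H$ with $N$ parts, in which $M$ different unordered pairs of parts are each certified by a mode. Then
$$f_k(n)\ge (M/N^2)\,n^2-O(n^{3/2}).$$

*Proof.* Add a clique $z_1,\dots,z_r$, and name colours so that $z_c$ has colour $c$. Joining a new vertex to part of this clique imposes any desired list on it.

We first show, by a standard gadget argument (compare [10]), that any condition on the colours of $O(1)$ vertices can be enforced exactly with $O(1)$ new vertices. It suffices to forbid a single assignment $(c_1,\dots,c_l)$ to vertices $(w_1,\dots,w_l)$.

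If $c_j=1$, put $a_j=w_j$. Otherwise let $a_j$ be a new neighbour of $w_j$ with list $\{1,c_j\}$. In both cases, $a_j$ can avoid colour 1 exactly when $w_j$ does not have colour $c_j$. Put $a_0=z_1$. Add an odd cycle with lists $\{1,2,3\}$, and join each of its vertices to exactly one of $a_0,\dots,a_l$, using all of them. An odd cycle with lists of size at least two is colourable unless all its lists are the same two-element set. So this cycle can be coloured exactly when some $a_j$ avoids colour 1, as required.

Now encode a choice of one of the $M$ modes in the colours of $O(1)$ new vertices. Encode each of the four coordinates of $p,q$ by new vertices $b_0,\dots,b_m$ whose colours must read $1,\dots,1,2,\dots,2$, beginning with 1 and ending with 2. This takes $O(m)$ conditions of bounded size. The coordinate equals $j$ exactly when $b_{j-1}$ and $b_j$ have different colours.

Assign a list to every row and column, depending on $\mu,p,q$. In an unpinned part, use the list of the part. In a part pinned at $p$ with triple $(c,c',c'')$, use the following lists, and do likewise for $q$.

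| | contains $p$ | does not contain $p$ |
|---|---|---|
| row | $\{c,c'\}$ | $\{c''\}$ |
| column | $\{c,c''\}$ | $\{c',c''\}$ |

For each vertex, the intersection of its row list and its column list is its list in $L_{\mu,p,q}$.

For each row and each column, add $r$ new vertices completely joined to it. Require the set of colours on these vertices to be the complement of its list. This complement is nonempty, and the condition involves only $O(1)$ vertices, all outside $H$.

The resulting graph $G$ has $Nm^2+O(m)$ vertices. The colourings of $G-V(H)$ impose on $H$ exactly the list assignments $L_{\mu,p,q}$. Hence $G$ is not $r$-colourable and has at least $Mm^4$ essential edges.

Choose the largest $m$ with $|V(G)|\le n-k-1$, so that $m^2=n/N-O(\sqrt n)$. Take a $k$-critical subgraph of $G$, and bring its order up to $n$ by a Hajós sum. ∎

**The case $k\ge6$.** Put $s=k-4$, and let $H$ be complete multipartite with parts $V_1,\dots,V_s$. Name the colours $1,\dots,s,\alpha,\beta,\gamma$.

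To certify $V_i,V_j$, pin $V_i$ with $(\alpha,\beta,i)$ and $V_j$ with $(\alpha,\gamma,j)$. Give every other $V_l$ the list $\{l\}$. All lists are singletons, and $V_i(p)V_j(q)$ is the only monochromatic edge. Lemma 7 with $N=s$ and $M=\binom s2$ proves (a).

In the next two cases, *matching* two parts $X,Y$ means adding the edges $X(p)Y(p)$ for all $p$.

**The case $k=5$.** Take seven parts $A_1,A_2,B_1,B_2,B_3,D_1,D_2$. Completely join each $A_i$ to each $B_j$, and $D_1$ to $D_2$. Match $A_i$ with $D_i$.

- To certify $A_i,B_j$, pin $D_i$ with $(1,2,3)$ and $B_j$ with $(4,2,3)$. Give $A_i$ the list $\{1,4\}$, the other $A$-part $\{1\}$, the other $D$-part $\{4\}$, and the other $B$-parts $\{3\}$.
- To certify $D_1,D_2$, pin $A_1$ with $(1,2,3)$ and $D_2$ with $(4,2,3)$. Give $D_1$ the list $\{1,4\}$, give $A_2$ the list $\{1\}$, and give all $B$-parts $\{4\}$.

In each mode, the vertex at position $p$ in the part with list $\{1,4\}$ is forced to have colour 4. This makes the required edge monochromatic. Colouring the rest of that part with 1 creates no other monochromatic edge. Thus $M=N=7$, and the density is $1/7$.

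**The case $k=4$.** Fix $\ell\ge1$ and take the $7\ell$ parts
$$A_1,\dots,A_{2\ell},\qquad B_{\ell+1},\dots,B_{3\ell},\qquad D_1,\dots,D_{3\ell}.$$
Match each $A_i$ with $D_i$ and each $B_j$ with $D_j$. Completely join $A_i$ to $B_j$ whenever $i<j$.

To certify such a pair, pin $D_i$ with $(1,2,3)$ and $D_j$ with $(2,1,3)$. Give the other $D$-parts the list $\{3\}$, all $A$-parts $\{1,3\}$, and all $B$-parts $\{2,3\}$. Both $A_i(p)$ and $B_j(q)$ are forced to have colour 3, so $H$ is not colourable from these lists.

Now colour each $A$-vertex 1 and each $B$-vertex 2, except that a vertex whose $D$-neighbour already has that colour receives 3. Among these vertices, colour 3 appears only at $A_i(p)$, at $B_j(q)$, and within $A_j$ and $B_i$ when those parts exist. There are no edges between $A_i$ and $B_i$, between $A_j$ and $B_j$, or between $A_j$ and $B_i$. So only $A_i(p)B_j(q)$ is monochromatic.

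Here $M=4\ell^2-\binom{\ell+1}2$ and $N=7\ell$, so $M/N^2=\frac1{14}-\frac1{98\ell}$. Since $\ell$ is arbitrary, (c) follows. ∎

## 6. Proof of Theorem 2(b)

Write $\bar N(v)=V(G)\setminus N(v)$, a set that includes $v$, and put $\bar d(v)=|\bar N(v)|$. An $n$-vertex graph has more than $\frac12(1-\frac1s)n^2$ edges exactly when
$$\sum_v\bar d(v)<n^2/s.\tag{2}$$

The first lemma refines the greedy proof of Turán's theorem.

**Lemma 8.** If (2) holds, there is a clique $x_1,\dots,x_{s+1}$ with $\sum_i\bar d(x_i)<(1+2/s)n$.

*Proof.* Choose $x_j$ to minimise $\bar d$ among the common neighbours of $x_1,\dots,x_{j-1}$, for as long as one exists. Put $D_j=\bar d(x_j)/n$ and $S_j=D_1+\dots+D_j$. The sequence $D_j$ is nondecreasing.

Suppose $S_j<1$, as is true for $j=0$. Then $x_{j+1}$ exists. For $i\le j$, let $p_in$ be the number of vertices of $\bar N(x_i)$ adjacent to all of $x_1,\dots,x_{i-1}$. Then $p_i\le D_i$, and these vertices have $\bar d\ge D_in$. All remaining vertices have $\bar d\ge D_{j+1}n$. By (2),
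$$\frac1s>D_{j+1}-\sum_{i\le j}p_i(D_{j+1}-D_i)\ge\sum_{i\le j}D_i^2+(1-S_j)D_{j+1}.\tag{3}$$

If $j<s$ and $S_{j+1}\ge1$, the right side is at least
$$\sum_{i\le j}D_i^2+(1-S_j)^2\ge\frac1{j+1}\ge\frac1s,$$
which is impossible. By induction, $S_s<1$.

Now (3) with $j=s$ gives $(1-S_s)D_{s+1}<(1-S_s^2)/s$. Hence $D_{s+1}<2/s$, and $S_{s+1}<1+2/s$. ∎

The second lemma is a dimension count. Linear algebra was used for a different purpose in [14], to count triangles in 4-critical graphs.

**Lemma 9.** Let $G$ be $k$-critical, put $t=k-3$, and let $K=\{x_1,\dots,x_t\}$ be a clique. For each $i$, let $V_i\subseteq\bar N(x_i)\setminus K$ be an independent set completely joined to $K\setminus\{x_i\}$. Put $C_i=\bar N(x_i)\setminus V_i$. Then for $i\ne j$,
$$e(V_i,V_j)\le|V_i||C_j|+|V_j||C_i|.$$

*Proof.* Let $E'$ be the set of edges between $V_i$ and $V_j$. For each pair
$$(w,z)\in(V_i\times C_j)\cup(V_j\times C_i),$$
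let $\xi_{w,z}\in\mathbb R^{E'}$ be the indicator vector of the edges of $E'$ that join $w$ to a neighbour of $z$. It suffices to show that these vectors span $\mathbb R^{E'}$.

Take $uv\in E'$ with $u\in V_i$ and $v\in V_j$. Let $\phi$ be a $(k-1)$-colouring of $G-uv$ with $\phi(x_l)=l$ for all $l$. The vertices $u,v$ have the same colour $\alpha$. Each $x_l$ is adjacent to $u$ or $v$, so $\alpha\notin[t]$. Let $\beta$ be the one remaining colour outside $[t]$.

The vertex $u$ has a neighbour $a$ of colour $i$, since otherwise recolouring $u$ would give a $(k-1)$-colouring of $G$. Then $a\in\bar N(x_i)$, and $a\notin V_i$ because $V_i$ is independent. So $a\in C_i$. Similarly, $v$ has a neighbour $b\in C_j$ of colour $j$.

Put $R=N(a)\cap V_i$ and $R'=N(b)\cap V_j$, so that $u\in R$ and $v\in R'$. Only the colours $\alpha,\beta$ occur on $R\cup R'$. Consider the vector
$$\sum_{w\in R,\ \phi(w)=\alpha}\xi_{w,b}\ -\sum_{w'\in R',\ \phi(w')=\beta}\xi_{w',a}.$$
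It is supported on the edges $ww'$ with $w\in R$ and $w'\in R'$. On such an edge its value is
$$\mathbf 1[\phi(w)=\alpha]-\mathbf 1[\phi(w')=\beta].$$
This is 0 on every properly coloured edge and 1 on $uv$. So the span contains the unit vector of $uv$, for every $uv\in E'$. ∎

To finish, let $s=k-4\ge39$ and $t=s+1$. Suppose that $n$ is large and that a $k$-critical graph $G$ on $n$ vertices satisfies (2). Take the clique $K=\{x_1,\dots,x_t\}$ from Lemma 8.

Delete one vertex outside $K$ and colour the rest with $k-1=t+2$ colours. Let the colour classes be $I_1,\dots,I_{t+2}$, where $x_i\in I_i$ for $i\le t$. Write $|I_{t+1}|+|I_{t+2}|=\eta n$. Every $v\in I_c$ has $\bar d(v)\ge|I_c|$, so (2) and Cauchy–Schwarz give
$$\frac1s>\frac{\eta^2}2+\frac{(1-\eta-1/n)^2}{t}\ge\frac{\eta^2}2+\frac{1-2\eta}{s+1}-o(1).$$
It follows that $(s\eta)^2\le2+4s\eta+o(1)$, and so $s\eta\le2+\sqrt6+o(1)$.

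For $i\le t$, let $V_i$ consist of the vertices of $I_i\setminus\{x_i\}$ adjacent to all of $K\setminus\{x_i\}$. Put $U=\bigcup_iV_i$ and write $|U|=\theta n$. A vertex of $U$ lies in one of the sets $\bar N(x_i)$. A vertex of $I_1\cup\dots\cup I_t$ outside $U\cup K$ lies in at least two. Therefore
$$1+\frac2s>\theta+2(1-\eta-\theta)-o(1).$$
Since $2+2(2+\sqrt6)<11$, this gives $\theta\ge1-11/s$ for large $n$. With $C_i$ as in Lemma 9,
$$\sum_i|C_i|=\sum_i\bar d(x_i)-|U|\le\frac{13n}s.$$

We bound $e(G[U])$ from below by (2), and from above by summing Lemma 9 over all pairs $i<j$:
$$\theta^2n^2-\frac{n^2}s\ \le\ 2e(G[U])\ \le\ 2|U|\sum_i|C_i|\ \le\ \frac{26\,\theta n^2}s.$$
Since $\theta>1/2$, we obtain $s\theta\le26+1/\theta<28$. But $s\theta\ge s-11\ge28$. This contradiction proves Theorem 2(b). ∎

## References

1. B. Aspvall, M. Plass and R. Tarjan, A linear-time algorithm for testing the truth of certain quantified Boolean formulas, *Inform. Process. Lett.* 8 (1979), 121–123.
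2. B. Barak, P. Raghavendra and D. Steurer, Rounding semidefinite programming hierarchies via global correlation, *Proc. FOCS* (2011).
3. T. F. Bloom, *Erdős Problems*, erdosproblems.com.
4. F. Chung and R. Graham, *Erdős on Graphs*, A K Peters, 1998.
5. G. A. Dirac, A property of 4-chromatic graphs and some remarks on critical graphs, *J. London Math. Soc.* 27 (1952), 85–92.
6. A. Dobrynin, L. Melnikov and A. Pyatkin, On 4-chromatic edge-critical regular graphs of high connectivity, *Discrete Math.* 260 (2003), 315–319.
7. A. Dobrynin, L. Melnikov and A. Pyatkin, Regular 4-critical graphs of even degree, *J. Graph Theory* 46 (2004), 103–130.
8. Z. Dvořák and C. Feghali, Solution to a problem of Grünbaum on the edge density of 4-critical planar graphs, *Combinatorica* 44 (2024); arXiv:2311.03132.
9. K. Edwards, The complexity of colouring problems on dense graphs, *Theoret. Comput. Sci.* 43 (1986), 337–343.
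10. M. Garey, D. Johnson and L. Stockmeyer, Some simplified NP-complete graph problems, *Theoret. Comput. Sci.* 1 (1976), 237–267.
11. T. Jensen and B. Toft, *Graph Coloring Problems*, Wiley, 1995.
12. C. Luo, J. Ma and T. Yang, On the maximum number of edges in $k$-critical graphs, *Combin. Probab. Comput.* 32 (2023); arXiv:2301.01656.
13. M. Simonovits, On colour-critical graphs, *Studia Sci. Math. Hungar.* 7 (1972), 67–81.
14. M. Stiebitz, Subgraphs of colour-critical graphs, *Combinatorica* 7 (1987), 303–312.
15. B. Toft, On the maximal number of edges of critical $k$-chromatic graphs, *Studia Sci. Math. Hungar.* 5 (1970), 461–470.
16. B. Toft, Two theorems on critical 4-chromatic graphs, *Studia Sci. Math. Hungar.* 7 (1972), 83–89.
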